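\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Convex Bodies with Constant Central Sections\\ and Constant Projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study convex bodies whose central hyperplane sections have constant volume
and whose orthogonal hyperplane projections have constant volume. Each property
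alone is shared by an infinite-dimensional family of nonspherical bodies. We
prove that, in every dimension, only Euclidean balls centered at the origin have
both. No symmetry, smoothness, or closeness to a ball is assumed, and the two
constants are not assumed to be equal. The proof rests on a maximum principle
obtained by alternating two involutions of the boundary, one reversing the
radial direction and the other reversing the normal.
\end{abstract}

\noindent{\small\textit{2020 Mathematics Subject Classification.}
Primary 52A20; Secondary 52A38, 52A40.}

\noindent{\small\textit{Key words and phrases.} Central sections, orthogonal
projections, constant brightness, constant section, characterizations of the
ball, maximum principle.}

\section{Introduction}

Let $n\geq2$ and let $K\subset\R^n$ be a convex body. Its \emph{central section
function} and its \emph{projection function} are
\[
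 A_K(\xi)=\bigl|K\cap\xi^\perp\bigr|_{n-1},\qquad
 P_K(\xi)=\bigl|K\mid\xi^\perp\bigr|_{n-1},\qquad \xi\in\Sph^{n-1}.
\]
Here $|\cdot|_{n-1}$ is $(n-1)$-dimensional volume and $K\mid\xi^\perp$ is the
orthogonal projection of $K$ onto $\xi^\perp$.

By the theorems of Funk and Aleksandrov, either function determines an
origin-symmetric body among origin-symmetric bodies. Without symmetry, neither
function identifies even the ball. Nonspherical bodies of \emph{constant
brightness}, for which $P_K$ is constant, go back to Blaschke. Nonspherical
convex bodies of \emph{constant section}, for which $A_K$ is constant, arise
from the radial functions $(1+\varepsilon\varphi)^{1/(n-1)}$ with $\varphi$
smooth and odd. We refer to \cite{Gardner} for these facts, and to \cite{ANRY}
for a survey of questions about bodies that share constancy properties with the
ball.

For general bodies the two functions are insufficient even together. Ryabogin
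and Yaskin \cite{RY} found noncongruent bodies with the same $A_K$ and $P_K$.
Nazarov, Ryabogin, and Zvavitch \cite{NRZ1} showed that in even dimensions
$n\geq4$ the volumes of the maximal sections can be made to agree as well.
Recently Zvavitch \cite{Z} proved that simultaneous inequalities between the two
functions do not order the volumes. One of his nonsymmetric examples has
constant brightness, and its section function is constant up to an error of
second order in the perturbation. This leads to the following question.

\begin{question}
Suppose that, for some constants $a$ and $b$,
\begin{equation}\label{eq:problem}
 A_K(\xi)=a\quad\text{and}\quad P_K(\xi)=b
 \qquad\text{for all }\xi\in\Sph^{n-1}.
\end{equation}
Must $K$ be a Euclidean ball?
\end{question}

One always has $a\leq b$, and the case $a=b$ is easy; see \eqref{eq:delta}.
That case includes all bodies with a hyperplane of symmetry through the origin,
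so bodies of revolution about an axis through the origin say nothing about the
problem. The difficulty is to exclude $a<b$. The same difficulty is pointed out
in \cite{NRZ1} for maximal sections, whose constancy alone does not characterize
the ball \cite{NRZ2}. To our knowledge, the question above was open in every
dimension $n\geq3$, even for smooth bodies close to a ball.

The closest affirmative results combine two kinds of projection data. Nakajima
\cite{Nakajima} proved that a smooth body of constant width and constant
brightness in $\R^3$ is a ball, and Howard \cite{Howard} removed the smoothness
assumption; see \cite{HH} for higher-dimensional versions. Our main theorem
answers the mixed question in all dimensions.

\begin{theorem}\label{thm:main}
Let $n\geq2$. A convex body $K\subset\R^n$ satisfying \eqref{eq:problem} is a
Euclidean ball centered at the origin.
\end{theorem}

Equivalently, if the intersection body and the projection body of $K$ are both
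balls, then so is $K$. After a linear change of variables, the theorem also
shows that if $A_K/A_{\mathcal E}$ and $P_K/P_{\mathcal E}$ are constant for a
centered ellipsoid $\mathcal E$, then $K$ is a dilate of $\mathcal E$.

The two hypotheses pair the boundary points in different ways. Constant section
relates the curvatures at the ends of a chord through the origin. Constant
brightness relates the curvatures at points with opposite normals. We follow one
quantity through both pairings: the quotient $f/h^{n-1}$ of the curvature
function by a power of the support function. Write $b/a=1+\delta$, and suppose
for orientation that the maximum of this quotient is $1+t$, with $t$ small.
Passing through both pairings raises the quotient by about $t^2$ and lowers it
by about $2\delta$, so $2\delta$ is at least about $t^2$. On the other hand, the
bound on the quotient is an elliptic inequality for the radial function, and it
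gives $2\delta\leq t^2/(n-1)$. These estimates are incompatible.

Most of the work goes into removing the smallness assumption. The gain
deteriorates at boundary points close to the origin. For $n\leq21$ we control
this by a lower bound for the radial function, obtained with Talenti's
symmetrization method \cite{Talenti}. For $n\geq22$ we use an $L^2$ version of
the maximum principle. Both arguments end with a few evaluations of elementary
functions, which are recorded in the text.

Section~\ref{sec:formulas} contains the local formulas and an a priori estimate.
Section~\ref{sec:low} proves Theorem~\ref{thm:main} for $3\leq n\leq21$, and
Section~\ref{sec:high} proves it for $n\geq22$.

\section{Radial and normal antipodal formulas}\label{sec:formulas}

Throughout, $K$ satisfies \eqref{eq:problem}, $m=n-1$, and $\gamma=1+1/m$.
Integrals over subsets of $\Sph^m$ are taken with respect to the invariant
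probability measure $\sigma$. The symbols $\nabla$, $\nabla^2$, and $\Delta$
denote spherical derivatives, and $x_+=\max\{x,0\}$.

By Cauchy's projection formula and the injectivity of the cosine transform on
even measures \cite[Appendices A and C]{Gardner}, the even part of the surface
area measure of $K$ is a multiple of $\sigma$. Hence $K$ has a bounded curvature
function $f$, normalized to be $1$ for the unit ball. In particular, $K$ has no
facets. Some hyperplane through the origin meets the interior of $K$, so $a>0$.
The origin is therefore an interior point, since otherwise some central section
would be a facet.

Let $\rho$ and $h$ be the radial and support functions of $K$, and put
$w=\rho^m$ and $k=h^m$. By Funk's theorem the even part of $w$ is constant.
After a dilation we have
\begin{equation}\label{eq:basic}
 w(v)+w(-v)=2,\qquad f(u)+f(-u)=2+2\delta,\qquad k(u)+k(-u)\geq2,
\end{equation}
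where $1+\delta=b/a$. The second relation holds almost everywhere, and the third
follows from the first because $h\geq\rho$. Set
\[
 \ell=\log\rho,\qquad y=|\nabla\ell|^2,\qquad Y=1+y .
\]
The normalized surface area of $K$ is $1+\delta=\int f=\int w\sqrt Y$, and
$\int w=1$. Thus
\begin{equation}\label{eq:delta}
 \delta=\int_{\Sph^m}w\bigl(\sqrt Y-1\bigr).
\end{equation}
If $\delta=0$, then $\rho$ is constant and the theorem follows. For $n=2$, take
$u$ at which $\rho$ is largest. Then $\rho$ is smallest at $-u$, so $h=\rho$ at
$\pm u$, the width of $K$ is $2$, and $\delta=0$.
\emph{From now on we assume that $m\geq2$ and $\delta>0$, and we seek a
contradiction.}

The next lemma shows that the hypotheses supply all the regularity we need. Put
\[
 \nu(v)=\frac{v-\nabla\ell}{\sqrt Y},\qquad
 H=I+\nabla\ell\otimes\nabla\ell-\nabla^2\ell,\qquad
 q=\frac{\Delta w}{mw},\qquad G=\frac fk\circ\nu .
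\]
Here $\nu(v)$ is the outer unit normal at $\rho(v)v$.

\begin{lemma}\label{lem:regularity}
The function $\rho$ is of class $C^{1,1}$. The map $\nu$ is a bijection of
$\Sph^m$ up to null sets, and it preserves null sets in both directions. Almost
everywhere, $H$ is positive definite and
\begin{equation}\label{eq:jacobian}
 k\circ\nu=wY^{-m/2},\qquad \det H=\frac{Y^{m+1}}{G},\qquad
 \operatorname{Jac}\nu=\frac{Y^{(m+1)/2}}{G}.
\end{equation}
\end{lemma}

\begin{proof}
The function $1/\rho$ is the restriction of the convex gauge of $K$, so $w$ is
semiconcave. By \eqref{eq:basic} it is also semiconvex, and hence it is
$C^{1,1}$. The gradient of the gauge at $v$ is $(v-\nabla\ell)/\rho$, and its
Hessian on $v^\perp$ is $H/\rho$. Therefore $H\geq0$, $h\circ\nu=\rho/\sqrt Y$,
and $\nu$ is a Lipschitz surjection with Jacobian $Y^{-(m+1)/2}\det H$.

Being Lipschitz, $\nu$ takes null sets to null sets. It pushes
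$w\sqrt Y\dd\sigma$ forward to $f\dd\sigma$, so preimages of null sets are null
too. Almost every $u$ is the normal at exactly one boundary point. The area
formula now gives $(f\circ\nu)\operatorname{Jac}\nu=w\sqrt Y$ almost everywhere,
and the remaining assertions follow.
\end{proof}

All pointwise relations below are understood almost everywhere. A star denotes
evaluation at $-v$. Thus $w^*=2-w$, and with $r=w/w^*$ we have
\begin{equation}\label{eq:star}
 y^*=r^2y,\qquad q^*=-rq .
\end{equation}
We shall use the nonnegative function
\[
 g(x)=e^x-1-m\bigl(1-e^{-x/m}\bigr).
\]
Its derivative $2e^{(1-1/m)x/2}\sinh(\gamma x/2)$ is log-concave on
$(0,\infty)$, and hence so is $g$. For $x\geq0$ we have
\begin{equation}\label{eq:g}
 g(x)\geq\frac\gamma2x^2,\qquad g(x)\geq e^x-1-x\geq(e^{x/2}-1)^2 .
\end{equation}

\begin{lemma}\label{lem:local}
We have
\begin{align}
 1+q&\leq(m+1)Y-mY^\gamma G^{-1/m}=G-Yg\bigl(\log(G/Y)\bigr),\label{eq:radial}\\
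 1+q&\leq G_0+Y\log(G/G_0)\qquad\text{for every }G_0>0.\label{eq:tangent}
\end{align}
Moreover, the direction $u=-\nu(-v)$ satisfies
\begin{equation}\label{eq:normal}
 k(u)\geq w,\qquad f(u)-k(u)\leq2\delta+w^*(Y^*)^{-m/2}(1-G^*),
\end{equation}
where the right-hand sides are evaluated at $v$.
\end{lemma}

\begin{proof}
Differentiating $w=e^{m\ell}$ gives
\begin{equation}\label{eq:wH}
 wH=wI+(m+1)w\,\nabla\ell\otimes\nabla\ell-\tfrac1m\nabla^2w .
\end{equation}
Hence $1+q=(m+1)Y-\tr H$, and \eqref{eq:radial} follows from
$\tr H\geq m(\det H)^{1/m}$. Since $m(1-x^{-1/m})\leq\log x$, we get
$1+q\leq Y+Y\log(G/Y)$. Together with $Y+Y\log(G_0/Y)\leq G_0$, this gives
\eqref{eq:tangent}.

Finally, $k(-u)=w^*(Y^*)^{-m/2}\leq w^*$ and $f(-u)=k(-u)G^*$. By
\eqref{eq:basic}, $k(u)\geq2-k(-u)\geq w$ and
$f(u)-k(u)\leq2\delta+k(-u)-f(-u)$.
\end{proof}

We shall work on the set $\Omega=\{w<1\}$. It is disjoint from $-\Omega$, so
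$\sigma(\Omega)\leq1/2$, and $r\leq w$ on it. The integrand in \eqref{eq:delta}
is $\sqrt{w^2+p}-w$, where $p=w^2y$ is even. For fixed $p$, this expression
decreases in $w$ and is at most $p/(2w)$. It vanishes almost everywhere on
$\{w=1\}$. Pairing $v$ with $-v$, we obtain
\begin{equation}\label{eq:delta-bounds}
 \delta\leq2\int_\Omega w\bigl(\sqrt Y-1\bigr),\qquad
 \delta\leq\int_\Omega ry .
\end{equation}

If $\varphi$ is Lipschitz and vanishes outside $\Omega$, then
\begin{equation}\label{eq:poincare}
 \int\varphi^2\leq\frac1m\int|\nabla\varphi|^2,\qquad
 \Bigl(\int|\varphi|\Bigr)^2\leq\frac5{12m}\int|\nabla\varphi|^2 .
\end{equation}
The first is the Poincar\'e inequality for the odd function
$\phi=\varphi-\varphi^*$. For the second, expand $\operatorname{sgn}\phi$ in
spherical harmonics. Its component of degree one has squared norm at most
$n(\int|v_1|)^2\leq3/4$, and the other odd harmonics have eigenvalues at least
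$3m$. The Cauchy--Schwarz inequality gives
$(\int\phi\operatorname{sgn}\phi)^2\leq\frac1m(\frac34+\frac1{12})\int|\nabla\phi|^2$,
as required.

We also need a consequence of the spherical isoperimetric inequality. A cap of
radius $\pi/2-\theta$ has measure
\[
 \mathcal C(\theta)=b_m\int_\theta^{\pi/2}\cos^{m-1}x\dd x,\qquad
 b_m=\frac{\Gamma(\frac{m+1}2)}{\sqrt\pi\,\Gamma(\frac m2)}\leq\sqrt{\frac m{2\pi}},
\]
and we put $\mathcal C(\theta)=0$ for $\theta\geq\pi/2$. If $u$ is within
distance $\theta<\pi/2$ of $\{\rho\geq R\}$, then $h(u)\geq R\cos\theta$. Hence,
for $\theta_0\geq0$,
\begin{equation}\label{eq:levy}
 \sigma\{\rho<R\}\leq\mathcal C(\theta_0)\quad\Longrightarrow\quad
 \sigma\{h<R\cos\theta\}\leq\mathcal C(\theta_0+\theta).
\end{equation}

\begin{lemma}\label{lem:apriori}
If $m\geq3$, then
\[
 \delta\leq\frac2{2m-5},\qquad
 \int_\Omega\Bigl(2w\log\frac1w+4\bigl(1-\sqrt w\bigr)^2\Bigr)\leq\frac{2m}{2m-5}.
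\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:levy} with $R=1$ and $\theta_0=0$. With the Wallis inequality
$\Gamma(x+1)\geq\sqrt{x+1/4}\,\Gamma(x+1/2)$, it gives
\[
 2\int\Bigl(\frac1h-1\Bigr)_+
 \leq\frac{\Gamma(\frac{m-1}2)\Gamma(\frac{m+1}2)}{\Gamma(\frac m2)^2}-1
 \leq\frac1{2m-3}.
\]
Since $f\leq2+2\delta$, the substitution $u=\nu(v)$ yields
\[
 \frac{1+\delta}{2m-3}\geq\int\Bigl(\frac1h-1\Bigr)_+f
 \geq\int_\Omega w\Bigl(\frac Y\rho-\sqrt Y\Bigr)
 \geq\int_\Omega w\Bigl(\frac1m\log\frac1w+\frac y2\Bigr).
\]
By \eqref{eq:delta-bounds} the last integral is at least $\delta/2$. This proves
the first assertion and shows that the left-hand side is at most $1/(2m-5)$. The
second assertion follows because $m\int_\Omega wy\geq4\int_\Omega(1-\sqrt w)^2$
by \eqref{eq:poincare}.
\end{proof}

\section{Rigidity in dimensions $3\leq n\leq21$}\label{sec:low}

In this section $2\leq m\leq20$. Put $w_0=\min w=\min k$ and
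\[
 \Lambda=\max\Bigl\{1,\esssup_{\{k<1\}}\frac fk\Bigr\},\qquad
 Q=\Lambda-1,\qquad L=\log\Lambda,\qquad c=\Lambda^{-1/m},\qquad t=m(1-c).
\]
Since $k\circ\nu\leq w$, we have $G\leq\Lambda$ on $\Omega$. We first bound
$\delta$ from above and $w_0$ from below in terms of $\Lambda$. The maximum
principle then gives a conflicting lower bound for $\delta$.

\subsection{Estimates for the surface area and the radial function}

On $\Omega$ we have $(\det H)^{1/m}\geq cY^\gamma$, and therefore
\begin{equation}\label{eq:elliptic}
 \Delta\ell=m+y-\tr H\leq t-\beta y,\qquad\text{where }\beta=mc-1 .
\end{equation}

\begin{lemma}\label{lem:upper}
We have $2\delta\leq(1-c)(1-w_0)$. In particular, $\Lambda>1$. If $c\geq1/2$,
then
\begin{equation}\label{eq:upper}
 2m\delta\leq\min\Bigl\{\frac{t^2}{1.2+t},\ t\log2\Bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
Put $S=\sqrt Y$ and $X=2\nabla\ell/(1+S)$. Then
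$\dv X=\frac2{1+S}\tr(M\nabla^2\ell)$, where $M$ has eigenvalue $1/S$ in the
direction of $\nabla\ell$ and is the identity on its orthogonal complement. On
$\Omega$,
\begin{gather*}
 \tr\bigl(M(I+\nabla\ell\otimes\nabla\ell)\bigr)=m-1+S\leq\tfrac m2(1+S),\\
 \tr(MH)\geq m(S^{-1}\det H)^{1/m}\geq mcS\geq\tfrac{mc}2(1+S).
\end{gather*}
Hence $\dv X\leq t$ on $\Omega$. By \eqref{eq:delta-bounds},
\[
 m\delta\leq\int_\Omega\langle\nabla w,X\rangle
 =\int_\Omega(1-w)\dv X\leq\frac t2(1-w_0).
\]

If $c\geq1/2$, then $\beta\geq0$ and $\Delta\ell\leq t$ on $\Omega$. Thus
$\int_\Omega|\nabla\ell|^2\leq t\int_\Omega|\ell|$, and \eqref{eq:poincare}
gives $2\int_\Omega\log(1/w)\leq5t/6$. The function $x\mapsto\log(2-e^{-x})$ is
increasing and concave, and it vanishes at $0$. By \eqref{eq:delta-bounds} and
Jensen's inequality,
\[
 2m\delta\leq2m\int_\Omega ry=2\int_\Omega\log(2-w)\,\Delta\ell
 \leq t\log\bigl(2-e^{-5t/6}\bigr).
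\]
Finally, comparing derivatives shows that $\log(2-e^{-x})\leq x/(1+x)$.
\end{proof}

To estimate $w_0$, define
\[
 \kappa_m=\sum_{j=1,3,5,\ldots}\frac m{j(j+m-1)}.
\]
Then $\kappa_2=2\log2$, $\kappa_3=\frac32$, and
$\kappa_4=\frac23+\frac43\log2$. Each term is concave in $m$, so
$\kappa_m\leq\frac32+\frac{m-3}8$ for $m\geq3$.

\begin{lemma}\label{lem:harnack}
\begin{enumerate}
\item[(i)] If $c\leq1/2$, then $w_0\Lambda\geq1$.
\item[(ii)] If $c\geq1/2$, then $w_0\geq e^{-\kappa_mt}$.
\item[(iii)] If $c\geq1/2$ and $m\geq5$, then $w_0\Lambda\geq e^{-0.09m-0.16}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:elliptic}, $\dv(e^{\beta\ell}\nabla\ell)\leq te^{\beta\ell}$ on
$\Omega$. We symmetrize as in \cite{Talenti}. Let $\mu(s)=\sigma\{\ell<s\}$. For
almost every $s<0$, the coarea formula and the Cauchy--Schwarz inequality give
\[
 \bigl(\operatorname{Per}\{\ell<s\}\bigr)^2
 \leq\mu'(s)\int_{\{\ell=s\}}|\nabla\ell|
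 \leq\mu'(s)\,t\int_{\{\ell<s\}}e^{\beta(\ell-s)},
\]
with boundary measures normalized by the same factor as $\sigma$. Let
$\ell^\#(\theta)$ be the increasing rearrangement of $\min\{\ell,0\}$, as a
function of the distance $\theta$ from a pole. It is Lipschitz, with
$m\ell^\#(0)=\log w_0$ and $\ell^\#(\pi/2)=0$. The isoperimetric inequality
turns the last estimate into
\begin{equation}\label{eq:talenti}
 (\ell^\#)'(\theta)\leq t\int_0^\theta
 e^{\beta(\ell^\#(x)-\ell^\#(\theta))}
 \Bigl(\frac{\sin x}{\sin\theta}\Bigr)^{m-1}\dd x .
\end{equation}
Equality holds for $\beta^{-1}\log\Phi$, where $\Phi$ is the radial solution of
$\Delta\Phi=t\beta\Phi$ with $\Phi(0)=1$. Here and below the case $\beta=0$ is
understood as a limit. The function $\Phi$ is positive on $[0,\pi/2]$, because
$t\beta>-m$ and the first Dirichlet eigenvalue of the hemisphere is $m$.

If $\beta\leq0$, the right-hand side of \eqref{eq:talenti} is a nondecreasing
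Volterra functional of $(\ell^\#)'$. If $\beta>0$, then \eqref{eq:talenti} is a
linear Volterra inequality with positive kernel for $e^{\beta\ell^\#}$. In both
cases Gronwall's lemma gives
\begin{equation}\label{eq:w0}
 \log w_0\geq-\frac m\beta\log\Phi(\pi/2).
\end{equation}
Since $t+\beta=m-1$, we have
$\Phi(\theta)={}_2F_1(t,\beta;\frac m2;\sin^2\frac\theta2)$. Gauss's second
summation theorem \cite[Theorem 3.5.4]{AAR} and Euler's product give
\[
 \Phi(\pi/2)
 =\frac{\sqrt\pi\,\Gamma(\frac m2)}{\Gamma(\frac{\beta+1}2)\Gamma(\frac{t+1}2)}
 =\prod_{j=1,3,5,\ldots}\Bigl(1+\frac{t\beta}{j(j+m-1)}\Bigr).
\]
Assertion (ii) follows from the product and $\log(1+x)\leq x$.

Next, rewrite \eqref{eq:w0} as $\log(w_0\Lambda)\geq F(c)/(c-1/m)$, where
\[
 F(c)=\log\frac{\Gamma(\frac{mc}2)\Gamma(\frac{m+1-mc}2)}{\sqrt\pi\,\Gamma(\frac m2)}
 -(mc-1)\log c .
\]
This function vanishes at $1/m$, at $1$, and, by the duplication formula, at
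$1/2$. For $m=2$ the zero at $1/2$ is double. With $\psi=\Gamma'/\Gamma$, the
series $\psi'(x)=\sum_{i\geq0}(x+i)^{-2}$ gives
\[
 0<-\psi''(x)\leq\frac1{x^2}+\frac2{x^3},\qquad
 \psi'(x)\leq\frac1x+\frac1{x^2},\qquad
 \psi'\Bigl(x+\frac12\Bigr)\leq\frac1x .
\]
The first bound implies $F'''(c)\geq m/(2c^2)>0$. Hence $F(c)/(c-1/m)$ has the
sign of $(c-\frac12)(c-1)$, which proves (i).

The other two bounds show that $F+\frac m2\chi$ is concave, where
$\chi(c)=c\log c-(1-c)\log(1-c)$. This sum vanishes at $1/2$ and $1$, so
$F\geq-\frac m2\chi$ on $[1/2,1]$. For (iii) it therefore suffices to check that
\[
 \chi(c)\leq(0.18+0.32\varepsilon)(c-\varepsilon)
 \qquad\text{for }\tfrac12\leq c\leq1,\quad0\leq\varepsilon\leq\tfrac15 .
\]
By concavity in $\varepsilon$, only $\varepsilon=0$ and $\varepsilon=1/5$ matter.
The concave functions $\chi(c)-0.18c$ and $\chi(c)-0.244(c-0.2)$ are largest
where $c(1-c)$ equals $e^{-1.82}$ and $e^{-1.756}$, respectively. Their maxima
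are below $-0.0005$ and $-0.002$.
\end{proof}

\subsection{The maximum principle}

\begin{lemma}\label{lem:max}
Let $1<Y_1<\Lambda$ and put $w_1=w_0Y_1^{m/2}$. At least one of the following
holds:
\begin{enumerate}
\item[(a)] $2\delta\geq w_0(\Lambda-1-t)$;
\item[(b)] $2\delta\geq w_1Y_1\,g(L-\log Y_1)$;
\item[(c)] $w_1\leq1$ and
$\displaystyle2\delta\geq\frac{\gamma(w_1Q)^2}{2(2-w_1)+\gamma w_1Q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $G^*<1$ at some $v$. Then the middle expression in
\eqref{eq:radial}, taken at $-v$, decreases in $Y^*\geq1$. By \eqref{eq:star} it
follows that $q>0$ and $G^*\geq(1+rq/m)^{-m}$. The function
$\phi(x)=1-(1+x/m)^{-m}$ satisfies
$\phi'=(1-\phi)^\gamma\leq(1-\gamma\phi/2)^2$, and so
$\phi(x)\leq x/(1+\gamma x/2)$ for $x\geq0$. Thus, whatever the value of $G^*$,
\begin{equation}\label{eq:far}
 w^*(1-G^*)_+\leq\frac{wq_+}{1+\gamma rq_+/2}.
\end{equation}

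Let $0<\varepsilon<Q$. By Lemma~\ref{lem:regularity}, we can choose $v$ outside
all exceptional null sets so that $u=-\nu(-v)$ satisfies $k(u)<1$ and
$f(u)\geq(\Lambda-\varepsilon)k(u)$. By \eqref{eq:normal} and \eqref{eq:far}, we
have $v\in\Omega$ and
\begin{equation}\label{eq:max}
 2\delta+\varepsilon\geq wQ-\frac{wq_+}{1+\gamma rq_+/2}.
\end{equation}
At this point $G\leq\Lambda$, so \eqref{eq:radial} gives
$q\leq Q-Yg(L-\log Y)$. Also $w\geq w_0Y^{m/2}$, because $k\circ\nu\geq w_0$.

If $Y\leq Y_1$, then $Q-Yg(L-\log Y)=(m+1)Y-1-mcY^\gamma\geq0$. Hence
\[
 2\delta+\varepsilon\geq w_0Y^{1+m/2}g(L-\log Y).
\]
The right-hand side is log-concave in $\log Y$, so it is smallest at $Y=1$ or at
$Y=Y_1$. These two values are the bounds in (a) and (b).

If $Y>Y_1$, then $w_1\leq w<1$. Using $q_+\leq Q$ in \eqref{eq:max}, we get
\[
 2\delta+\varepsilon\geq\frac{\gamma(wQ)^2}{2(2-w)+\gamma wQ},
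\]
and this expression increases with $w$. It remains to let
$\varepsilon\downarrow0$.
\end{proof}

\subsection{Comparison of the estimates}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $3\leq n\leq21$]
We choose $Y_1$ so that all three alternatives of Lemma~\ref{lem:max} fail.

\smallskip
\emph{Case 1: $c\leq1/2$.} Take $Y_1=1/c$. Lemmas~\ref{lem:upper} and
\ref{lem:harnack}(i) give
\[
 w_0\geq c^m,\qquad w_1\geq c^{m/2},\qquad 2\delta\leq(1-c)(1-c^m)<1-c .
\]
The bound in (a) is at least $1-(1+t)c^m\geq1-c$. Indeed, $(m+1-mc)c^{m-1}$
increases on $(0,1/2]$, and its value at $1/2$ is $(m+2)2^{-m}\leq1$.

For $m\geq3$, \eqref{eq:g} shows that the bound in (b) is at least
\[
 c^{-m/2}\bigl(1-c^{(m-1)/2}\bigr)^2\geq2(1-c)^2\geq1-c .
\]
For $m=2$ it is at least $(1-\sqrt c)^2(1+2\sqrt c)/c$. This exceeds
$(1-c)(1-c^2)$, because $c(1+c)\leq\frac34$ and
$(1+\sqrt c)^2<\frac43(1+2\sqrt c)$.

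Finally, $w_1Q\geq c^{-m/2}-c^{m/2}$. This implies $w_1Q\geq3(1-c)$ and
$\gamma w_1Q\geq2$. The bound in (c) is therefore at least $w_1Q/3\geq1-c$.

\smallskip
\emph{Case 2: $c\geq1/2$,} so that $0<t\leq m/2$. Take
$Y_1=\Lambda^{(m-1)/(2m)}$.

We begin with (a). Lemma~\ref{lem:harnack}(ii), minimized over $c$, gives
$\log(w_0\Lambda)\geq-m(\kappa_m-1-\log\kappa_m)$. We use this for $m\leq4$. For
$m\geq5$ we use Lemma~\ref{lem:harnack}(iii), where by log-concavity it suffices
to evaluate at $m=5$ and $m=20$. The result is
\begin{equation}\label{eq:mw}
 mw_0\Lambda\geq
 \begin{cases}1.77,&m=2,\\ 2.25,&m=3,4,\\ 2.70,&5\leq m\leq20.\end{cases}
\end{equation}
Put $\Theta(t)=1-(1+t)e^{-t}$. Since $\Lambda\geq e^t$, alternative (a) and
\eqref{eq:upper} imply
\begin{equation}\label{eq:C}
 mw_0\Lambda\leq C(t):=\frac{t^2}{(1.2+t)\Theta(t)}.
\end{equation}
The function $t^2/\Theta(t)=(\int_0^1xe^{-tx}\dd x)^{-1}$ is convex, by the
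inequality $\mu_0\mu_2\leq2\mu_1^2$ for the moments of a log-concave function on
the half-line. Hence the maximum of $C$ on an interval is attained at an
endpoint. We have $C(0+)=5/3$, $C(1)<1.73$, $C(2)<2.11$, and $C(3)<2.68$. Since
$t\leq m/2$, the bounds \eqref{eq:mw} and \eqref{eq:C} conflict whenever
$t\leq3$.

If $t>3$, then $m\geq7$ and $1-(1+t)/\Lambda\geq1-4(0.85)^{20}>0.84$. So (a)
gives
\[
 2\delta\geq0.84\,e^{-0.09m-0.16}.
\]
For $m=7,8$ the right-hand side exceeds $0.348>\frac12\log2$, contrary to
\eqref{eq:upper}. For $9\leq m\leq20$ its product with $2m-5$ exceeds $4.1$; by
log-concavity it suffices to check $m=9$ and $m=20$. This contradicts
Lemma~\ref{lem:apriori}. Thus (a) fails.

To treat (b) and (c), put $U=w_1\sqrt\Lambda\,L/t$. We have
$L\geq t+t^2/(2m)$. Jensen's inequality applied to
$L/t=\int_0^1(1-tx/m)^{-1}\dd x$ gives $\log(L/t)\geq t/(2m)+t^2/(6m^2)$. By
Lemma~\ref{lem:harnack}(ii),
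\[
 \log U\geq-\Bigl(\kappa_m-\frac{m+1}4-\frac1{2m}\Bigr)t
 +\Bigl(\frac{m+1}{8m}+\frac1{6m^2}\Bigr)t^2 .
\]
The right-hand side is at least $-0.39t+\frac{11}{48}t^2$ for $m=2$, at least
$-\frac13t+\frac5{27}t^2$ for $m=3$, and at least $-\frac14t+\frac18t^2$ for
$m\geq4$. In all cases
\begin{equation}\label{eq:U}
 U\geq\max\{0.84,\ e^{-0.39t}\}.
\end{equation}

Since $L-\log Y_1=\gamma L/2$ and $Y_1=\sqrt{c\Lambda}$, alternative (b),
\eqref{eq:g}, and \eqref{eq:upper} imply
\[
 \frac{m\gamma^3}8\,(1.2+t)\,U\,\frac{L\sqrt c}t\leq1 .
\]
Here $m\gamma^3/8\geq27/32$, and $L\sqrt c/t=x/\sinh x$ with
$x=\frac12\log(1/c)$. The last factor is at least $0.98$, and it is at least
$0.99$ if $t\leq1/3$. For $t\geq1/3$ the left-hand side is therefore at least
$\frac{27}{32}\cdot1.53\cdot0.84\cdot0.98>1$. For $t\leq1/3$ we have
$(1.2+t)U\geq1.2$ by \eqref{eq:U}, and $\frac{27}{32}\cdot1.2\cdot0.99>1$. Thus
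(b) fails.

Finally, $Q\geq\sqrt\Lambda\,L$, so $w_1Q\geq0.84\,t$. Alternative (c) and
\eqref{eq:upper} imply
\[
 (0.84)^2(m+1)(1.2+t)\leq4-2w_1+0.84\,\gamma t .
\]
For $m\geq4$ this is false by comparison of coefficients. For $m=2,3$ it implies
$2w_1+0.85t\leq1.46$. But in these two cases Lemma~\ref{lem:harnack}(ii) gives
$w_1\geq e^{-1.14t}$, and the minimum of $2e^{-1.14t}+0.85t$ exceeds $1.48$.
Thus (c) fails as well, which contradicts Lemma~\ref{lem:max}.
\end{proof}

\section{Rigidity in dimensions $n\geq22$}\label{sec:high}

Now let $m\geq21$. The bound in Lemma~\ref{lem:harnack}(iii) decays
exponentially with $m$, so we replace $1/w_0$ by the average
\[
 Z=\int_{\{h<1\}}h^{-m-3}.
\]
In this section $\Lambda=1+Q\in(1,4]$ is a free parameter.

\subsection{An integrated maximum principle}

\begin{lemma}\label{lem:contraction}
Put $x=(\log(G/\Lambda))_+$. On $\Omega$,
\[
 (q-Q)_+\leq Yx,\qquad
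 \frac{(1-rQ-G^*)_+}{r\sqrt{G^*}}\leq2Y\sinh\frac x2 .
\]
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eq:tangent} with $G_0=\Lambda$. For the
second, put $G_0=1-rQ$. We may assume that $G^*<G_0$.

Suppose that $ry\leq1$, and put $x'=\log(G_0/G^*)>0$. Inequality
\eqref{eq:tangent} at $-v$ gives $Y^*x'\leq r(q-Q)\leq rYx$. Moreover,
$Y^*-rY=(1-r)(1-ry)\geq0$. By convexity of $\sinh$ on $[0,\infty)$,
\[
 \frac{G_0-G^*}{r\sqrt{G^*}}=\frac{2\sqrt{G_0}}r\sinh\frac{x'}2
 \leq\frac2r\cdot\frac{rY}{Y^*}\sinh\frac x2\leq2Y\sinh\frac x2 .
\]

Suppose now that $ry>1$. Adding \eqref{eq:wH} at $v$ and at $-v$ gives
\[
 \tfrac12(wH+w^*H^*)=I+(m+1)r\,\nabla\ell\otimes\nabla\ell .
\]
We also have $ww^*YY^*\geq ww^*(1+r)^2y=4ry$. By log-concavity of the
determinant and \eqref{eq:jacobian},
\[
 GG^*\geq\frac{(ww^*YY^*)^m}{(1+(m+1)ry)^2}\geq\frac{4^m}{(m+2)^2}\geq16 .
\]
Since $G^*<1$, it follows that $G\geq16\geq2\Lambda$. As $1/r<Y$, the left-hand
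side of the desired inequality is at most $Y/\sqrt{G^*}\leq Y\sqrt G/4$. The
right-hand side is $Y(G-\Lambda)/\sqrt{\Lambda G}\geq Y\sqrt G/4$.
\end{proof}

\begin{lemma}\label{lem:L2}
We have
\[
 \Bigl(\int_\Omega w\,(q-Q)_+^2\Bigr)^{1/2}\leq\frac{2\delta\sqrt Z}{\sqrt\Lambda-1}.
\]
\end{lemma}

\begin{proof}
Define the finite nonnegative quantities $N$ and $T$ by
\[
 N^2=\int_{\{h<1\}}(f-\Lambda k)_+^2\,h^{-m-3},\qquad
 T^2=\int_\Omega\rho^{m-3}\Bigl(2Y\sinh\frac x2\Bigr)^2 .
\]
We estimate $N$ in two parametrizations. The substitution $u=\nu(v)$ and
\eqref{eq:jacobian} give
\[
 N^2\geq\int_\Omega\rho^{m-3}Y^2\,\frac{(G-\Lambda)_+^2}G=\Lambda T^2 .
\]
Next, substitute $u=-\nu(-v)$, with Jacobian $(Y^*)^{(m+1)/2}/G^*$. If
$h(u)<1$, then \eqref{eq:normal} shows that $v\in\Omega$, that
$h(u)\geq\rho(v)$, and that
\[
 \bigl(f(u)-\Lambda k(u)\bigr)_+
 \leq2\delta+w\,(Y^*)^{-m/2}\,\frac{(1-rQ-G^*)_+}r .
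\]
Minkowski's inequality and Lemma~\ref{lem:contraction} give
\[
 N\leq2\delta\sqrt Z+
 \Bigl(\int_\Omega\rho^{m-3}\,\frac{(1-rQ-G^*)_+^2}{r^2G^*}\Bigr)^{1/2}
 \leq2\delta\sqrt Z+T .
\]
Hence $(\sqrt\Lambda-1)T\leq2\delta\sqrt Z$. Finally,
$T^2\geq\int_\Omega w(q-Q)_+^2$ by the first inequality of
Lemma~\ref{lem:contraction}.
\end{proof}

We apply this estimate to the energy $E=m\int_\Omega ry$. By
\eqref{eq:delta-bounds}, $E\geq m\delta>0$. Put
\[
 \alpha(w)=\arcsin(1-w),\qquad \omega(w)=w\artanh(1-w).
\]
On $(0,1)$ the maxima of $\omega$ and $\omega^2/w$ are $0.278\ldots$ and
$0.241\ldots$. The inequality $\artanh s\leq s/\sqrt{1-s^2}$ gives
$\omega\leq\omega/\sqrt w\leq\alpha$. By \eqref{eq:poincare} and integration by
parts,
\begin{equation}\label{eq:energy}
 \int_\Omega\alpha(w)^2\leq\frac1m\int_\Omega|\nabla\alpha(w)|^2
 =E=\int_\Omega\omega(w)\,q .
\end{equation}
Consequently,
\begin{equation}\label{eq:I}
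 I_1:=\int_\Omega\omega(w)\leq\min\Bigl\{0.14,\sqrt{E/2}\Bigr\},\qquad
 I_2:=\int_\Omega\frac{\omega(w)^2}w\leq\min\{0.35^2,E\}.
\end{equation}
Write $\Lambda=(1+\eta)^2$, so that $Q=\eta(2+\eta)$. By \eqref{eq:energy},
Lemma~\ref{lem:L2}, and $\delta\leq E/m$,
\[
 E\leq QI_1+\frac{2E\sqrt{I_2Z}}{m\eta}.
\]
Therefore
\begin{equation}\label{eq:absorb}
 E\leq2QI_1\qquad\text{whenever}\quad\frac{4\sqrt{I_2Z}}m\leq\eta\leq1 .
\end{equation}

\subsection{The estimate for the negative moment}

\begin{lemma}\label{lem:Z}
Let $0<\lambda<1$ and $0<d<1/2$. If $\sigma\{w<\lambda\}\leq\frac12-d$, then
\[
 Z\leq\lambda^{-8/7}\Bigl[d+\frac1{2\pi d}\Bigl(1+\frac1{21\pi d^2}\Bigr)\Bigr].
\]
In particular, $\sigma\{w<\lambda\}\leq0.3$ implies $Z\leq1.3\,\lambda^{-8/7}$.
\end{lemma}

\begin{proof}
Put $R=\lambda^{1/m}$ and choose $\theta_0$ with
$\mathcal C(\theta_0)=\frac12-d$. Then
$\tau_0=\tan\theta_0\geq\theta_0\geq d/b_m$. We use $\sigma\{h<1\}\leq1/2$,
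then \eqref{eq:levy}, and then the substitution $\tau=\tan\theta$:
\begin{align*}
 R^{m+3}Z&\leq\frac12+\int\bigl((R/h)^{m+3}-1\bigr)_+
 \leq d+b_m\int_0^{\pi/2-\theta_0}
 \frac{\cos^{m-1}(\theta_0+\theta)}{\cos^{m+3}\theta}\dd\theta\\
 &\leq d+b_m\int_0^{1/\tau_0}(1-\tau_0\tau)^{m-1}(1+\tau^2)\dd\tau
 \leq d+\frac{b_m}{m\tau_0}\Bigl(1+\frac2{m^2\tau_0^2}\Bigr).
\end{align*}
It remains to use $b_m^2\leq m/(2\pi)$ and $m\geq21$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $n\geq22$]
The integrand in Lemma~\ref{lem:apriori} decreases in $w$ and exceeds $2.944$ at
$w=0.03$, while $2m/(2m-5)\leq42/37$. Hence $\sigma\{w<0.03\}\leq0.386$.
Lemma~\ref{lem:Z}, with $d=0.114$, gives $Z\leq175$.

This bound improves itself. Suppose that $Z\leq Z_0\leq175$. By \eqref{eq:I}, we
may take $\eta=\sqrt{Z_0}/15$ in \eqref{eq:absorb}. For $0<\lambda<1$, put
$\mu=\sigma\{w<\lambda\}$ and $\omega_\lambda=\max_{(0,\lambda]}\omega$. Then
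\eqref{eq:energy} and \eqref{eq:absorb} give
\[
 \mu\,\alpha(\lambda)^2\leq2Q\bigl(\mu\,\omega_\lambda+0.28(\tfrac12-\mu)\bigr).
\]
If $\alpha(\lambda)^2>2Q(\omega_\lambda+0.187)$, this forces $\mu\leq0.3$, and
hence $Z\leq1.3\,\lambda^{-8/7}$. We apply this step four times:
\[
\begin{array}{c|c|c|c|c|c}
 Z_0&Q&\lambda&\alpha(\lambda)^2&2Q(\omega_\lambda+0.187)&1.3\,\lambda^{-8/7}\\ \hline
 175&<2.55&0.06&>1.494&<1.486&<33\\
 33&<0.92&0.22&>0.800&<0.768&<7.4\\
 7.4&<0.40&0.42&>0.382&<0.374&<3.6\\
 3.6&<0.27&0.50&>0.274&<0.253&<2.9
\end{array}
\]
Thus $Z\leq2.9$. The last row also gives $E\leq2QI_1<0.08$.

Finally, take $\eta=4\sqrt{EZ}/m<0.1$, which is admissible in \eqref{eq:absorb}
because $I_2\leq E$. Since $I_1\leq\sqrt{E/2}$, we obtain
\[
 E\leq2\eta(2+\eta)\sqrt{E/2}
 =\frac{4(2+\eta)\sqrt{2Z}}m\,E\leq\frac{20.3}{m}\,E .
\]
This is impossible for $m\geq21$ and $E>0$. Hence $\delta=0$ in every dimension,
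and \eqref{eq:delta} shows that $K$ is a ball centered at the origin.
\end{proof}

\begin{remark}
The section hypothesis entered only through the pointwise identity $w+w^*=2$.
Constant maximal sections give no such identity. The proof therefore does not
decide the question recorded in \cite{NRZ1}, whether a nonspherical body in
$\R^n$, $n\geq3$, can have constant maximal sections and constant brightness.
\end{remark}

\end{document}
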